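\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Half}{\mathbb H}
\newcommand{\Disk}{\mathbb D}
\newcommand{\A}{\mathbf A}
\newcommand{\cent}{\mathbf c}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\p}{\partial}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\crad}{\operatorname{crad}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{aside}{\begin{quote}\small\sffamily$\clubsuit$ }{\end{quote}}

\title{The scaling limit of the $\lambda$-SAW near loop-erased walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

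\begin{abstract}
We prove that for every $\lambda$ in an open interval containing $1$, the chordal $\lambda$-SAW on $\Z^2$, with a suitable weight per step, converges to $SLE_\kappa$ with central charge $-2\lambda$. In a multiply connected domain with both endpoints on the outer boundary, the limit is the measure that Lawler defined using the Brownian loop measure.
\end{abstract}
\maketitle

\section{Introduction}

The Schramm-Loewner evolution $SLE_\kappa$ was introduced in \cite{Sch} to describe scaling limits of critical planar curves. For $\kappa\le4$ the curves are simple, and their dependence on the domain is governed by
\begin{equation}\label{bc}
 b=\frac{6-\kappa}{2\kappa},\qquad \cent=b\,(3\kappa-8).
\end{equation}
Removing a set $K$ from a domain $D$ multiplies the $SLE_\kappa$ measure by
\[ 1\{\gamma\cap K=\emptyset\}\,\exp\Big\{\frac\cent2\,m_D(\gamma,K)\Big\}, \]
where $m_D(\gamma,K)$ is the Brownian measure of the loops in $D$ that meet both sets \cite{LSW03,LW}. Lawler \cite{L11} took this rule as the definition of $SLE_\kappa$ in multiply connected domains; see \cite{AB} for later constructions.

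The motivation for that definition is a lattice model which obeys the rule exactly. The $\lambda$-SAW of Kozdron and Lawler \cite{KL07} gives a self-avoiding walk $\gamma$ the weight $\exp\{-\beta|\gamma|+\lambda m(\gamma)\}$, where $m(\gamma)$ is the random walk measure of the loops that meet it. The conjecture, in \cite[Section 6]{KL07} and \cite[Section 2]{L11}, is that at a critical value of $\beta$ the walk converges to $SLE_\kappa$ with $\cent=-2\lambda$. For $\lambda=1$ the model is loop-erased walk and the conjecture is a theorem \cite{LSW04,Zh}. For $\lambda=0$ it is the self-avoiding walk problem. To our knowledge convergence has not been proved for any $\lambda\ne1$.

We prove the following for all $\lambda$ sufficiently close to $1$.
\begin{itemize}
\item There is a $\beta_\lambda$ for which the chordal $\lambda$-SAW in every Jordan domain converges to $SLE_\kappa$ with $\cent=-2\lambda$. The values of $\kappa$ fill an open interval around $2$.
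\item If holes are removed from the domain, the walk converges to Lawler's measure. The ratio of the lattice partition functions converges to the ratio of his partition functions.
\end{itemize}
The conjectures in \cite{L11} contain more than this. We do not treat interior endpoints, endpoints on different boundary components, or the asymptotics of a single partition function. Our interval of $\lambda$ is not explicit.

Lattice models with a continuously varying central charge have been obtained from loop soup clusters \cite{Lu} and from loop-catchers \cite{Cai}. Convergence of random-cluster interfaces is the subject of the recent preprints \cite{Av,OAI}. For the $\lambda$-SAW with $\lambda\neq1$ we have no exact observable, no formula for the critical point, and no correlation inequality. Our argument is instead a renormalization group argument. In this it resembles the work on interacting dimers \cite{GMT}, although we use no expansion in the coupling constant.

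We change the weight of loops from $1$ to $\lambda$ one scale at a time, starting with the largest. A change at scale $r$ is a sum of about $(R/r)^2$ local terms in a domain of size $R$. The main estimate, Theorem \ref{key}, says that after one constant has been adjusted each term has expectation $O((r/R)^{2.1})$. This estimate holds for any model that is close to loop-erased walk, and it shows in turn that the model stays close. It also gives conformal invariance.

Several ideas are borrowed. Interpolating between lattice models is Kozma's method in \cite{Ko}. Section \ref{lerw} starts from the signed determinant formula of \cite{Ke,L14,BLV}. Estimates like those of Section \ref{mixsec} are known for loop-erased walk \cite{L20}. The last step is a version of the physicists' argument that a traceless stress tensor implies conformal invariance; compare \cite{DRC}.

The paper is arranged as follows. Section \ref{model} defines the model and states the theorem. Section \ref{prelim} collects random walk estimates. Section \ref{goodsec} says what it means to be close to loop-erased walk and derives the consequences. Sections \ref{lerw} and \ref{local} prove the main estimate. We construct $\beta_\lambda$ in Section \ref{flow} and identify the limit in Section \ref{conf}.

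\section{The lattice model}\label{model}

A \emph{lattice domain} is a finite connected set $A\subset\Z^2$ with connected complement. The closed unit squares centered at its points form the closure of a Jordan domain $D_A$. A \emph{marked domain} is a triple $\A=(A,z,w)$, where $z,w\in\p D_A$ are distinct midpoints of edges. Self-avoiding walks begin and end at midpoints of edges, and $|\gamma|$ is the number of vertices visited.

Let $m$ be the measure on unrooted loops obtained by giving each rooted nearest neighbor loop $\ell$ the weight $4^{-|\ell|}/|\ell|$. We also write $m$ for the Brownian loop measure. The \emph{radius} and \emph{center} of a loop are those of the smallest disk containing it.

A \emph{model} is a pair $(\Lambda,\beta)$, where $\Lambda$ is a positive function of the radius of a loop and $\beta$ is real. Let $m^\Lambda_A(V)$ and $m^\Lambda_A(V,V')$ be the $\Lambda m$-measure of the loops in $A$ that meet $V$, or both $V$ and $V'$. A self-avoiding walk from $z$ to $w$ in $A$ has weight
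\[ W_A(\gamma)=\exp\{-\beta|\gamma|+m_A^\Lambda(\gamma)\}. \]
This makes sense for any finite $A$. We write $Z_\A$ for the total weight and $\Prob_\A,\E_\A$ for the normalized measure. The $\lambda$-SAW is the case $\Lambda\equiv\lambda$. A superscript $0$ refers to the model $(1,\log4)$. This is the loop erasure of the random walk excursion from $z$ to $w$, and $Z^0_\A$ is the total weight of these excursions.

\begin{theorem}\label{main}
There exists $\epsilon_0>0$ such that if $|\lambda-1|<\epsilon_0$, there is a $\beta_\lambda$ for which the model $(\lambda,\beta_\lambda)$ has the following properties. Let $\kappa\in(0,4)$ be given by $\cent=-2\lambda$. Let $D$ be a Jordan domain with distinct boundary points $z,w$. Suppose that the two boundary arcs of $\A_n/n$ converge uniformly to those of $(D,z,w)$.
\begin{itemize}
\item Under $\Prob_{\A_n}$, the curve $\gamma/n$ converges in law to chordal $SLE_\kappa$ in $D$, in the uniform metric modulo reparametrization.
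\item Let $K\subset D$ be a finite union of disjoint closed Jordan domains with smooth boundaries. Under $\Prob_{\A_n\setminus nK}$, the curve $\gamma/n$ converges to Lawler's measure $\mu^\#_{D\setminus K}(z,w)$, and
\[ \lim_{n\to\infty}\frac{Z_{\A_n\setminus nK}}{Z_{\A_n}}
 =\E^{SLE_\kappa}_D\Big[1\{\gamma\cap K=\emptyset\}\,e^{\frac\cent2m_D(\gamma,K)}\Big]. \]
\end{itemize}
\end{theorem}

Every model is invariant under reversal and under the symmetries of the lattice. Two more properties are immediate from the definition.
\begin{itemize}
\item \textbf{Domain Markov property.} Given an initial segment $\omega$, a final segment $\omega'$, or both, the rest of the walk has the law of the model in the slit domain. We denote the slit domain by $\A\setminus\omega$, and so on; it is marked at the tips, and only the component containing them is kept.
\item \textbf{Boundary perturbation.} For any $K\subset A$ we have $W_{A\setminus K}=Y\,W_A$, where
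\[ Y(\gamma)=1\{\gamma\cap K=\emptyset\}\exp\{-m_A^\Lambda(\gamma,K)\}. \]
\end{itemize}
Take an independent Poisson collection of loops in $A$ with intensity $\Lambda m$, and let $\hat\gamma$ be the union of $\gamma$ and the loops that meet it. Then
\[ Q_\A(K):=Z_{\A\setminus K}/Z_\A=\E_\A[Y]=\Prob_\A\{\hat\gamma\cap K=\emptyset\}. \]
We call $K$ a \emph{hull} if $K\cup A^c$ is connected. For an initial segment $\omega$ and a final segment $\omega'$, let
\begin{equation}\label{X}
 X(\omega,\omega')=\frac{\Prob_\A(\omega,\omega')}{\Prob_\A(\omega)\Prob_\A(\omega')}
 =\frac{Z_{\A\setminus(\omega\cup\omega')}\,Z_\A}{Z_{\A\setminus\omega}\,Z_{\A\setminus\omega'}}\;e^{-m_A^\Lambda(\omega,\omega')}.
\end{equation}

\section{Preliminaries}\label{prelim}

Constants $c,C$ are positive and absolute unless we say otherwise. We translate the lattice so that the origin is a \emph{dual vertex}, that is, the center of a face. We write $B_s$ for the square $(-s,s)^2$ and for the set of vertices in it. The size of such a box is always a power of two. Let $\A_s^*$ be $B_s$, marked next to the midpoints of two opposite sides.

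\subsection{Conformal coordinates}

Let $g$ be a conformal or anticonformal map of $D_A$ onto $\Half$ with $g(z)=0$, $g(w)=\infty$. We use the following terms.
\begin{itemize}
\item The \emph{level} of a point is $\log|g|$, and its \emph{depth} is $\log(|g|/\Im g)$.
\item \emph{Slab} $j$ is the set of points with level in $[j,j+1)$. If it contains a vertex, $o_j$ is a vertex at bounded hyperbolic distance from $g^{-1}(ie^j)$.
\item $U(s)=\{|g-1|\le s\}$, and $d(v)$ is the Euclidean distance from $v$ to $\p D_A$.
\item We divide each slab into pieces whose hyperbolic diameter and inradius are comparable to a small constant. A \emph{cell} $\sigma$ is the set of vertices in one piece, if this is nonempty. It has a slab $j_\sigma$ and a size $d_\sigma\asymp d(v)$, $v\in\sigma$.
\end{itemize}
Neighboring vertices are at bounded hyperbolic distance, and a geodesic between vertices stays at bounded distance from the set of vertices. Hence half-disks such as $U(s)$ can be replaced by hulls at the cost of a bounded factor in $s$. By reflection and the Koebe theorem, changing a domain outside a half-disk causes bounded distortion in a smaller concentric half-disk. We use both facts without comment.

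We say that $\A_n/R_n$ \emph{converges} if $R_n\to\infty$ and the maps $g_n^{-1}/R_n$, suitably normalized, converge locally uniformly to a conformal map.

\subsection{Random walk estimates}

Let $G_A$ and $H_A$ be the random walk Green's function and Poisson kernel, and let $\hat G=\min\{G_A,1\}$. The next lemma lists known estimates that hold uniformly over lattice domains; see \cite{Ch}, \cite[Section 3]{CW} and \cite[Section 5]{LSW04}. We also use the Harnack inequality and the Beurling estimate freely.

\begin{lemma}\label{rw}
Let $f:D_A\to\Half$ be conformal, and let $o$ be a vertex at bounded hyperbolic distance from $f^{-1}(i)$.
\begin{enumerate}
\item[(a)] If $u,v$ are at hyperbolic distance $T$, then $ce^{-CT}\le\hat G(u,v)\le Ce^{-cT}$. Also $\hat G(u,v)\hat G(v,v')\le C\hat G(u,v')$.
\item[(b)] Random walk from $o$ leaves $A$ through $\{|f|\le C\}$ with probability at least $c$.
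\item[(c)] (Boundary Harnack principle.) Suppose $u\ge0$ vanishes off $A$ and is harmonic at the vertices with $|f|<C$. Then $u(v)\asymp u(o)\hat G(o,v)$ for $|f(v)|\le1$. The ratio of two such functions is constant on $\{|f|\le s\}$ up to a factor $1+O(s^c)$.
\end{enumerate}
\end{lemma}

The \emph{shadow} of a vertex $v$ is the half-disk $\{|f-\Re f(v)|\le C\,\Im f(v)\}$. If the shadows of vertices $v_i$ have bounded overlap, then
\begin{equation}\label{shadow}
 \sum_i\hat G(o,v_i)\le C\,\Prob^o\{\text{random walk comes within $d(v_i)/10$ of some }v_i\}.
\end{equation}
Indeed, by (b) the expected number of these balls that the walk visits is bounded, wherever it starts.

For a cell $\sigma$, let $G_\sigma=\hat G(o_{j_\sigma},v)$ with $v\in\sigma$. Applying \eqref{shadow} at each depth and using (a), we get, for every slab,
\begin{equation}\label{sum}
 \sum_{\sigma\text{ of depth}\ge T}G_\sigma^{3/2}\le Ce^{-cT}.
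\end{equation}

\begin{lemma}\label{rw2}
Let $V(s)=\{|f|\le s\}$, and let $v(s)$ be a vertex at bounded distance from $f^{-1}(is)$. Suppose $s'\le s/C$ and put $G=\hat G(v(s),v(s'))$.
\begin{enumerate}
\item[(a)] In a lattice subdomain that contains $V(s)$ and is marked outside $V(s)$, the random walk excursion meets $V(s')$ with probability at most $CG^2$.
\item[(b)] The loops in $A$ that meet $V(s')$ and leave $V(s)$ have measure at most $CG^2$.
\item[(c)] The loops in $A$ that meet a given cell and have hyperbolic diameter at least $T\ge c$ have measure at most $Ce^{-cT}$.
\item[(d)] If $\omega$ lies below level $0$ and $\omega'$ above level $T\ge C$, then $|X^0(\omega,\omega')-1|\le Ce^{-cT}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v=v(s/C')$ for a suitable constant $C'$. Lemma \ref{rw}(c) gives $H(\cdot,w)\le CG\,H(v,w)$ on $V(s')$. Applied to the probability of hitting $V(s')$, it shows that the walks from $z$ to $V(s')$ have weight at most $CG\,H(v,z)$. The Harnack inequality gives $Z^0\ge cH(v,z)H(v,w)$, and (a) follows.

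The measure in (b) is $\sum_k\tr(P^k)/k$, where $P$ is the kernel of a round trip between the two sets. By Lemma \ref{rw}(c), $P$ is dominated by a rank one kernel of trace $CG^2$. For (c) with $T$ large, cover the vertices at distance $T$ by shadows with bounded overlap, and use (b) and \eqref{shadow}. For bounded $T$, the loops have Euclidean diameter at least $cd_\sigma$ and those that stay within bounded distance have bounded measure.

For (d), let $o$ be a vertex of bounded depth at level $T/2$, and let $w'$ be the tip of $\omega'$. By Lemma \ref{rw}(c), both $Z^0_{\A\setminus(\omega\cup\omega')}/Z^0_{\A\setminus\omega}$ and $Z^0_{\A\setminus\omega'}/Z^0_\A$ equal $H_{A\setminus\omega'}(o,w')/H_A(o,w)$ up to a factor $1+O(e^{-cT})$. The loop term in \eqref{X} is bounded by (b).
\end{proof}

\section{Models close to loop-erased walk}\label{goodsec}

Fix a small $s_*$ such that $Q^0(K)\ge3/4$ whenever $K\subset U(s_*)$, and fix a large $T_*$.

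\medskip\noindent\textbf{Definition.} A model is \emph{$\delta$-good at size $N$} if $|\Lambda-1|\le\delta$ and the following hold for every marked domain contained in a translate of $B_N$ and every choice of $g$.
\begin{enumerate}
\item[(G1)] $|Q(K)-Q^0(K)|\le\delta$ for every hull $K\subset U(s_*)$.
\item[(G2)] $|\log X(\omega,\omega')-\log X^0(\omega,\omega')|\le\delta$ if $\omega$ lies below level $0$ and $\omega'$ above level $T_*$.
\end{enumerate}
In this section the model is $\delta$-good with $\delta$ smaller than an absolute constant, and all domains fit in a translate of $B_N$. No constant depends on $N$.

\subsection{Hitting estimates}

Fix a large constant $C_1$. For $A\supset B_\rho$, let $h_A(\rho,s)$ be the largest probability that random walk leaves $B_{s/2}$ before it leaves $A$, over starting points joined to $B_\rho$ inside $A\cap B_{C_1\rho}$. We set $h_A=1$ if $s\le 2C_1\rho$. The function $h_A$ increases with $A$, and
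\begin{equation}\label{hsub}
 h_A(\rho,s)\le h_A(\rho,\rho')\,h_{A'}(\rho',s)\qquad\text{if }\rho\le\rho'\le s,\quad A\cup B_{\rho'}\subset A'.
\end{equation}

\begin{proposition}\label{hit}
\leavevmode
\begin{enumerate}
\item[(a)] $\hat\gamma$ comes within bounded hyperbolic distance of a cell $\sigma$ with probability at most $CG_\sigma^{1.9}$. It meets a given slab at depth $T$ or more with probability at most $Ce^{-cT}$.
\item[(b)] Suppose $K\cup\p D_A$ is closed and connected, and $K$ is at extremal distance at least $T$ in $D_A$ from some curve joining $z$ to $w$. Then $\Prob\{\hat\gamma\cap K\ne\emptyset\}\le Ce^{-cT}$.
\item[(c)] If $B_\rho\subset A$ and $z,w\in\p B_\rho$, then $\Prob\{\hat\gamma\not\subset B_s\}\le Ch_A(\rho,s)^{1.8}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be large and $s_i=L^{-i}$. Let $v_i$ be a vertex near the top of $U(s_i)$, and put $G_i=\hat G(v_i,v_{i+1})$, so that $cL^{-C}\le G_i\le CL^{-c}$. Stop $\gamma$ just before it enters $U(s_i)$. In the coordinates of the slit domain, $U(s_{i+1})$ lies in a hull inside $U(C/L)$. By (G1) and Lemma \ref{rw2}(a), the conditional probability of entering $U(s_{i+1})$ is at most $CG_i^2+\delta$.

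Choose $L$ so that the constants that occur once per step are less than $G_i^{-1/100}$, and then require $\delta\le c^2L^{-2C}$. Multiplying and using Lemma \ref{rw}(a), we see that $\gamma$ meets $U(s_k)$ with probability at most $C\hat G(v_0,v_k)^{1.95}$. If $U(s_i)$ is the smallest of these sets that $\gamma$ meets, a loop of $\hat\gamma$ that reaches $U(s_k)$ must leave $U(s_{i+1})$. Lemma \ref{rw2}(b) and a sum over $i$ give
\begin{equation}\label{halfdisk}
 \Prob\{\hat\gamma\cap U(s_k)\ne\emptyset\}\le C\hat G(v_0,v_k)^{1.9}.
\end{equation}
Together with \eqref{sum}, this proves (a).

For (b), let $T_j$ be the least depth of $K$ in slab $j$. Near a point of that depth, $K$ contains a continuum of hyperbolic diameter at least $c$. The given curve crosses every slab. So the curves that join the two within slabs $j-2,\dots,j+2$ have modulus at least $c/(1+T_j)$. These families have bounded overlap, and hence $\sum_j(1+T_j)^{-1}\le C/T$. By (a), the probability is at most $C\sum_je^{-cT_j}\le Ce^{-c'T}$.

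For (c), take $K=\overline{D_A}\setminus B_s$; we may assume $s>2C_1\rho$. As in (b), $\sum_je^{-cT_j}\le C$. The geodesic from $z$ to $w$ has diameter $O(\rho)$ by the Gehring--Hayman theorem, so each $o_j$ is an allowed starting point for $h=h_A(\rho,s)$ if $C_1$ is large. In slab $j$, choose vertices $v_i\in K$ with disjoint shadows whose fivefold enlargements cover the vertices of $K$ in the slab. By \eqref{shadow}, $\sum_i\hat G(o_j,v_i)\le Ch$, and each term is at most $Ce^{-cT_j}$. By \eqref{halfdisk}, slab $j$ contributes at most $C\sum_i\hat G(o_j,v_i)^{1.9}\le Ce^{-cT_j}h^{1.8}$.
\end{proof}

By (b) and the Markov property, once $\gamma$ has reached level $j+T$ it returns to level $j$ with probability at most $Ce^{-cT}$. This remains true given an initial segment below level $j$ or a final segment above level $j+2T$. We call such a return \emph{backtracking}.

\subsection{Mixing}\label{mixsec}

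\begin{proposition}\label{mix}
If $\omega$ lies below level $0$ and $\omega'$ above level $T\ge C$, then $|X(\omega,\omega')-1|\le Ce^{-c\sqrt T}$.

Consequently, let $\A'$ be obtained from $\A$ by removing an initial segment below level $0$, or a hull $K\subset U(s_*)$. Then the laws under $\Prob_\A$ and $\Prob_{\A'}$ of the part of $\gamma$ above level $T$ differ by at most $Ce^{-c\sqrt T}$ in total variation.
\end{proposition}

\begin{proof}
Let $\Delta(T)$ be the supremum of $|X-1|$ at separation $T$. We claim that if $\Delta(T)\le1$ and $T$ is large, then
\begin{equation}\label{square}
 \Delta(4T)\le\Delta(T)^2+Ce^{-cT}.
\end{equation}
By (G2) and Lemma \ref{rw2}(d), $\Delta(T_0)\le Ce^{-cT_0}+2\delta$. Starting from a large $T_0$ and iterating \eqref{square} then proves the first statement.

Let $\omega'$ lie above level $4T$. Let $\xi$ be the part of $\gamma$ after its last visit to level $T$ or below, and put $f(\xi)=X(\omega,\xi)-1$. Then $|f|\le\Delta(T)$ and
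\[ X(\omega,\omega')-1=\E[f(\xi)\mid\omega']-\E[f(\xi)]. \]
Let $\zeta$ be the part of $\gamma$ before its first visit to level $3T$ or above. Under both measures, except with probability $Ce^{-cT}$, the walk stays above level $2T$ after $\zeta$. On this event $\zeta$ determines the tip of $\xi$ and the part $A'$ of $A\setminus\xi$ below level $2T$. With $K=(A\setminus\xi)\setminus A'$,
\[ \frac{\Prob_{\A'}(\omega)}{\Prob_{\A\setminus\xi}(\omega)}
 =Y(\omega)\,\frac{Q_{\A\setminus(\xi\cup\omega)}(K)}{Q_{\A\setminus\xi}(K)}=1+O(e^{-cT}), \]
by Proposition \ref{hit}(b) and Lemma \ref{rw2}(b). So on this event $f(\xi)$ is within $Ce^{-cT}$ of a function of $\zeta$ that is bounded by $\Delta(T)$. Conditioning on $\omega'$ changes the law of $\zeta$ by a factor within $\Delta(T)$ of $1$. This proves \eqref{square}.

If a segment is removed, apply the first statement to the part of $\gamma$ after its last visit to level $T/2$, and exclude backtracking. If a hull is removed, the density of $\Prob_{\A'}$ is $Y/Q$ with $Q\ge1/2$. Up to an error $Ce^{-cT}$ in $L^1$, $Y$ is a function of the walk stopped at level $T/4$. So the first statement applies again.
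\end{proof}

\begin{lemma}\label{core}
Suppose $\A_n/R_n$ and $\A_n'/R_n$ have the same limit, and fix $T$. The model may depend on $n$. We can remove from each domain an initial segment below level $-T$ and a final segment above level $T$ so that the slit domains $\tilde\A_n,\tilde\A'_n$ have the same marked points, and $\hat\gamma$ in either one stays in $\tilde A_n\cap\tilde A_n'$ with probability tending to one.

If, in addition, $K_n,K_n'\subset U(s_*)$ are hulls and $(\A_n\setminus K_n)/R_n$ and $(\A'_n\setminus K'_n)/R_n$ have the same limit, then $Q_{\A_n}(K_n)-Q_{\A'_n}(K'_n)\to0$.
\end{lemma}

\begin{proof}
Let the initial segments follow the geodesics from $z_n$ and $z_n'$. Between levels $-T_n$ and $-T$ we use the same lattice path in both domains, where $T_n\to\infty$ slowly. Do the same at the other end. The rescaled slit domains have the same limit and agree in fixed neighborhoods of the tips. In the coordinates of either one, the points not in the other therefore lie in a bounded range of levels and at depth tending to infinity. Proposition \ref{hit}(a) gives the first statement.

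It follows that $Z_{\tilde\A_n}/Z_{\tilde\A'_n}\to1$. With the same segments, this also holds after the hulls are removed. So $Q_{\tilde\A_n}(K_n)-Q_{\tilde\A'_n}(K'_n)\to0$. By Proposition \ref{mix}, removing the segments changes $Q$ by at most $Ce^{-c\sqrt T}$. Let $T\to\infty$.
\end{proof}

\subsection{Convergence to $SLE$}

For a hull $K$ in $\Half$ away from $0$, let $\Phi_K$ map $\Half\setminus K$ conformally onto $\Half$, with $\Phi_K(0)=0$ and $\Phi_K(\zeta)\sim\zeta$ at infinity. We use $g$ to identify hulls in other domains with hulls in $\Half$.

\begin{proposition}\label{conv}
Consider a sequence of $\delta$-good models with $\sup|\Lambda_n-\lambda|\to0$, and let $R_n\to\infty$. Suppose there is $b>0$ such that $Q_{\A_n}(K_n)\to\Phi_K'(0)^b$ whenever $K_n\subset U(s_*/4)$ are hulls and $\A_n/R_n$, $(\A_n\setminus K_n)/R_n$ converge to $D$, $D\setminus K$. Then for every convergent sequence $\A_n/R_n$, the curve $g_n(\gamma)$ converges to $SLE_\kappa$, where $b$ and $\cent=-2\lambda$ are given by \eqref{bc}.

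In particular, for $\delta_n$-good models with $\delta_n\to0$, the limit is $SLE_2$.
\end{proposition}

\begin{proof}
Proposition \ref{hit}(b) and the Markov property bound the probability of an unforced crossing of a quadrilateral with large modulus. This is the condition of Kemppainen and Smirnov \cite{KS}. By their theorem the curves are tight, and every subsequential limit is a Loewner curve whose driving function $W$ is continuous and is the limit of the discrete driving functions. Write $\p_tg_t=2/(g_t-W_t)$.

Let $K$ be the half-disk of small radius $\varepsilon$ about a real $x$ with $|x|$ large. Stop the curve when it leaves a fixed half-disk about $0$. For the initial segments $\omega$, the quantity $Y(\omega)Q_{\A_n\setminus\omega}(K_n)$ is a bounded martingale. The loop term in $Y$ converges to its Brownian counterpart. Indeed, by Lemma \ref{rw2} the contributing loops that leave a large compact subset of $D$ have uniformly small measure, and for the others we use \cite{LTF} and the Beurling estimate. With $\Phi_t$ a hydrodynamically normalized map removing $g_t(K)$, it follows that
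\begin{equation}\label{mart}
 \Phi_t'(W_t)^b\exp\Big\{\frac\lambda3\int_0^tS\Phi_s(W_s)\,ds\Big\}
\end{equation}
is a martingale. Here $S$ is the Schwarzian derivative, and we have used the formula for the loop measure from \cite{LSW03,LW}. The term of order $\varepsilon^2$ shows that
\[ \frac{b\,g_t'(x)^2}{(g_t(x)-W_t)^2}+2\lambda\int_0^t\frac{g_s'(x)^2\,ds}{(g_s(x)-W_s)^4} \]
is a martingale. Expanding at $x=\infty$, we find that $W_t$ and $3bW_t^2-(8b-2\lambda)t$ are local martingales. So $W$ is a Brownian motion with variance $\kappa$, where $b(3\kappa-8)=-2\lambda$. By the It\^o calculation in \cite[Section 5]{LSW03}, the drift of \eqref{mart} then vanishes only if $b=(6-\kappa)/2\kappa$.

The last statement follows from (G1), since $Q^0\to\Phi_K'(0)$ by Lemma \ref{rw}(c) and convergence of the Green's function.
\end{proof}

Suppose $A\supset B_\rho$, and let $E_\rho$ be the event that $\gamma$ meets $B_\rho$. On this event, the \emph{inner segment} at scale $\rho$ runs from the first entrance to $B_\rho$ to the last exit. The two remaining pieces are the \emph{outer parts}, and $\A_\rho$ is the domain slit by them. It contains $B_\rho$ and is marked on $\p B_\rho$. We write $h(\rho,s)=h_{A_\rho}(\rho,s)$.

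\begin{proposition}\label{three}
If $A\supset B_s$ and $\rho\le s$, then
\[ \Prob(E_\rho)\le C(\rho/s)^{1/2},\qquad \E[h(\rho,s)^{1.8};E_\rho]\le C(\rho/s)^{2.3}. \]
\end{proposition}

\begin{proof}
By \eqref{hsub} and the Markov property, it suffices to prove the bounds $CL^{-3/4}$ and $CL^{-2.4}$ for $s=L\rho$, where $L$ is fixed, $C$ does not depend on $L$, and $\delta\to0$, $\rho\to\infty$. We may assume that the marked points lie on $\p B_s$. If the depth of the origin tends to infinity, $\Prob(E_\rho)\to0$ by Proposition \ref{hit}(a). Otherwise a subsequence converges and the walk converges to $SLE_2$. The first bound is then the one-point estimate \cite{Be}.

The Beurling estimate gives $h\le CL^{-1/2}$. So for the second bound we need to show $\E[h;E_\rho]\le CL^{-2}$. Given the outer parts, the inner segment stays in $B_{C\rho}$ with probability at least $1/2$. When it does, $h$ is at most a constant times the excursion measure across $B_{cs}\setminus B_{C\rho}$ in the complement of the whole curve. It is enough to bound this quantity for $SLE_2$.

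In $\Half$, let $\zeta$ have argument $\theta$ and imaginary part $y$. Let $\mathcal E$ be the Brownian excursion measure in $\Half\setminus\gamma$ between the circles of radii $\varepsilon y$ and $cy$ about $\zeta$. Set $\mathcal E=0$ if $\gamma$ misses the smaller disk. The expectation $e(\theta)$ of $\mathcal E$ depends only on $\theta$ and $\varepsilon$. By subharmonicity, $\mathcal E$ is at most a constant times the harmonic measure of $B(\zeta,2\varepsilon y)$ in $\Half\setminus\gamma$, averaged over starting points in $B(\zeta,2cy)$. Harmonic measure has total mass one. So the average of $\mathcal E$ over $\zeta$ in a hyperbolic unit ball is $O(\varepsilon^2)$, and $\int_0^\pi e(\theta)\,d\theta\le C\varepsilon^2$.

To get a bound for every $\theta$, first run the curve until the conformal radius at $\zeta$ has decreased by a fixed factor. The new angle is a killed radial Bessel process at a fixed time. Its density is bounded uniformly in the starting point \cite[Section 2]{LR}. By distortion and the integrated bound, with changed constants in the radii, $e(\theta)\le C\varepsilon^2$.
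\end{proof}

\section{Loop-erased walk near a point}\label{lerw}

A \emph{chord} of $B_s$ is an unoriented self-avoiding walk in $B_s$ between two boundary points. For a function $f$ on chords, let
\[ f[\gamma]=\sum_{\eta\subset\gamma}f(\eta),\qquad \|f\|=\sup_{A\supset B_{2s}}\E^0_\A\sum_{\eta\subset\gamma}|f(\eta)|. \]
Let $\crad$ denote conformal radius, and for $y\in D_A$ put
\[ \G_\A(y)=(\crad_{D_A}(y)/R)^{-3/4}\,\sin^3\arg g(y). \]

\begin{proposition}\label{expand}
For every $L_1$ there are $\tau_0>0$ and $C<\infty$ such that the following holds if $s=\tau R$, $\tau\le\tau_0$, and $R$ is large enough depending on $\tau$. Suppose $f$ is invariant under rotation by $\pi/2$. Then there is a number $\alpha$ such that for all $\A$ with $B_R\subset A$ and $d(0)\le L_1R$,
\[ \big|\E^0_\A f[\gamma]-\alpha\,\G_\A(0)\big|\le C\tau^{5/2}\|f\|. \]
\end{proposition}

\begin{aside}
The expectation has an expansion with exponents $3/4,7/4,11/4,\ldots$ The terms with exponent $7/4$ have spin one or two, so the symmetry of $\Z^2$ removes them. What matters is that the next exponent is larger than $2$.
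\end{aside}

\begin{proof}
\emph{A determinant.} Fix a chord $\eta$ and a dual vertex $y$ adjacent to one of its edges. Orient $\eta$ so that $y$ is on its left. Let $v_1,v_2$ be the vertices just beyond its ends. A \emph{spinor} is a function on the double cover branched at $y$ that changes sign between the sheets. Equivalently, the edges crossing a ray from $y$ get weight $-1/4$. Let $G^q,H^q,m^q$ be the signed Green's function, Poisson kernel and loop measure. We evaluate spinors along a lift of $\eta$.

If $\eta\subset\gamma$, every loop in $A$ with odd winding about $y$ meets $\gamma$. Hence $m_A(\gamma)=m_A^q(\gamma)+2m_A(\mathrm{odd})$. The sign of the weight of $\gamma$ is determined by the side of $\gamma$ on which $y$ lies, and so by the direction in which $\eta$ is traversed. This sign cancels the one in Fomin's identity \cite{Fo} for the two remaining pieces of $\gamma$. As in \cite{L14,BLV}, we obtain
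\begin{equation}\label{fomin}
 Z_\A^0\,\Prob_\A^0\{\eta\subset\gamma\}=e^{2m_A(\mathrm{odd})}\,4^{-|\eta|}\det(G_A^q|_\eta)\,
 \det\begin{pmatrix}H^q_{A\setminus\eta}(v_1,z)&H^q_{A\setminus\eta}(v_1,w)\\ H^q_{A\setminus\eta}(v_2,z)&H^q_{A\setminus\eta}(v_2,w)\end{pmatrix}.
\end{equation}
The lifts of $z$ and $w$ are joined along the left boundary arc. This makes the right side nonnegative.

Let $\mathsf b(\eta)$ be the sum of the absolute value of the last determinant over all pairs of marked points of $B=B_{4s}$. Write $G_\circ=G^q_{B_R}$. For a harmonic spinor $u$ on $B$, let $\|u\|$ be its supremum on $B$ and its boundary. Let $\tilde u$ be $u$ minus the harmonic extension of $u|_\eta$ to $B_R\setminus\eta$ with zero outer boundary values. Put
\[ \B(u,u')=\tilde u(v_1)\tilde u'(v_2)-\tilde u(v_2)\tilde u'(v_1),\qquad
 \langle u,u'\rangle=u|_\eta^{\,T}\,(G_\circ|_\eta)^{-1}\,u'|_\eta. \]
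Expanding $\tilde u,\tilde u'$ in the Poisson kernels of $B\setminus\eta$ gives
\[ |\B(u,u')|\le C\|u\|\|u'\|\,\mathsf b(\eta). \]
Also $|\langle u,u'\rangle|\le C\|u\|\|u'\|$. This is because $\langle u,u\rangle$ is the least Dirichlet energy of an extension of $u|_\eta$ to $B_R$, and we can use $u$ times a cutoff function.

Let $\Gamma=G_A^q-G_\circ$. It is harmonic in each variable in $B_R$ and bounded on $B_{R/2}\times B_{R/2}$. Define $Su(v)=\langle\Gamma(v,\cdot),u\rangle$. Representing $\Gamma$ by the Poisson kernel of $B_{8s}$ shows that $S$ has nuclear norm at most $C\sup_{B_{8s}\times B_{8s}}|\Gamma|$. Let $u_z=H_A^q(\cdot,z)$ and $u_w=H_A^q(\cdot,w)$. We have
\[ H^q_{A\setminus\eta}(v,z)=u_z(v)-G_A^q(v,\cdot)|_\eta\,(G_A^q|_\eta)^{-1}u_z|_\eta. \]
Substituting $u_z=(1+S)u$ turns the right side into $\tilde u(v)$. Therefore the product of the two determinants in \eqref{fomin} equals
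\begin{equation}\label{schur}
 \det(G_\circ|_\eta)\,\det(1+S)\,\B\big((1+S)^{-1}u_z,(1+S)^{-1}u_w\big).
\end{equation}

\emph{Expansion.} Let $R\to\infty$ with $\tau$ fixed. By compactness we may assume that the rescaled domains, the marked points as seen from the origin, and $y/R$ converge. Bounded harmonic spinors converge along subsequences, uniformly near the branch point, because random walk makes an odd loop around $y$ with positive probability at each scale. The limits are series in half-integer powers of $\xi=(v-y)/R$ and $\bar\xi$. On the lattice, we let $\xi^{k/2}$ stand for the harmonic spinor in $B_{8s}$ with these boundary values. All $o(1)$ errors below are absorbed by taking $R$ large.

Divide $u_z,u_w$ by $H_A(v_0,z),H_A(v_0,w)$, where $v_0$ is a vertex next to $y$. Let $\zeta$ be the coordinate in $\Disk$ with $y$ at the origin. The normalized $u_z$ converges to
\[ \Re\frac{2(\zeta\,\overline{\zeta(z)})^{1/2}}{1-\zeta\,\overline{\zeta(z)}}. \]
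Indeed, by Lemma \ref{rw}(c) any limit is dominated by the Poisson kernel and asymptotic to it at $z$, and this determines a harmonic spinor. In particular, on $B_{8s}$,
\[ u_z=\Re(a_z\xi^{1/2}+a_z'\xi^{3/2})+O(\tau^{5/2}), \]
and similarly for $u_w$.

Let $\mathcal H$ be the real span of $\Re\xi^{1/2}$ and $\Im\xi^{1/2}$. Then $\Gamma=\Gamma_1+O(\tau^2)$, with $\Gamma_1\in\mathcal H\otimes\mathcal H$ of size $O(\tau)$. The operator $S_1$ associated with $\Gamma_1$ has range in $\mathcal H$. Since $\B$ is alternating and $\mathcal H$ is two-dimensional,
\[ \B(S_1u,u')+\B(u,S_1u')=(\tr S_1)\,\B(u,u'),\qquad u,u'\in\mathcal H. \]
So the terms of first order in $S_1$ cancel in \eqref{schur}, which becomes
\[ \det(G_\circ|_\eta)\,[\B(u_z,u_w)+O(\tau^3)\mathsf b(\eta)]. \]

We use two known asymptotic formulas. First, $e^{2m_A(\mathrm{odd})}\sim c\,\crad(y)^{1/4}$ \cite{BLV}. Second, $H_A(v_0,z)H_A(v_0,w)/Z_\A^0=c\sin^2\arg g(y)+o(1)$ \cite{KL05}. The explicit form of the limit gives $\Im(a_z\bar a_w)=\pm c\,(R/\crad(y))\sin\arg g(y)$, with a fixed sign. Put $\mathsf w(\eta)=R^{1/4}4^{-|\eta|}\det(G_\circ|_\eta)$. We conclude that
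\begin{equation}\label{modes}
 \frac{\Prob_\A^0\{\eta\subset\gamma\}}{\mathsf w(\eta)}
 =\G_\A(y)\,\B_0+\Re\big[c_1(y)\B_1+c_2(y)\B_2\big]+O(\tau^3)\,\mathsf b(\eta).
\end{equation}
Here $\B_0$ is a fixed multiple of $\B(\Re\xi^{1/2},\Im\xi^{1/2})$, and
\[ \B_1=\B(\xi^{3/2},\bar\xi^{1/2}),\qquad\B_2=\B(\xi^{3/2},\xi^{1/2}). \]
These three quantities do not depend on $\A$. The first is $O(\tau)\mathsf b(\eta)$ and the other two are $O(\tau^2)\mathsf b(\eta)$. By the Koebe theorem, $\G_\A,c_1,c_2$ are smooth functions of $y/R$ near $0$, with uniformly bounded derivatives.

\emph{Symmetry.} Rotating $(\eta,y)$ by $\pi/2$ preserves $\mathsf w,\mathsf b,\B_0$, and multiplies $\B_1$ by $i$ and $\B_2$ by $-1$. Average \eqref{modes} over the four rotations. Since $|y|\le C\tau R$, the average is
\[ \G_\A(0)\B_0+O(\tau^3)\mathsf b(\eta). \]

It remains to bound $\sum_\eta|f|\,\mathsf w\,\mathsf b$. Apply \eqref{fomin} in $B$ and sum over the marked points. The excursions in $B$ that reach $B_{2s}$ have bounded total weight, so
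\[ \sum_\eta|f(\eta)|\,s^{1/4}\,4^{-|\eta|}\det(G_B^q|_\eta)\,\mathsf b(\eta)\le C\|f\|. \]
The ratio $\det(G_\circ|_\eta)/\det(G_B^q|_\eta)$ is at most $\exp m_{B_R}(B_s,B_R\setminus B)$. For large $R$ this is $O(\log(1/\tau))$ by \cite{FL,LTF}. The total error is thus $O(\tau^{11/4}\log(1/\tau))\|f\|$.
\end{proof}

\section{Local observables}\label{local}

Let $F$ be a function of the set $\gamma\cap B_r$. Assume that $|F|\le1$, that $F(\emptyset)=0$, and that $F$ is invariant under rotation by $\pi/2$. For a model that is $\delta$-good at size $N$, and $r\le s\le N$, put
\[ \phi(\A)=\E_\A[F],\qquad M(s)=\sup_{A\supset B_s}|\phi(\A)|. \]
The supremum is over domains that fit in a translate of $B_N$. Let $p=2.1$.

\begin{theorem}\label{key}
There exist $\delta>0$ and $C<\infty$ such that if the model is $\delta$-good at size $N$ and $\phi(\A_N^*)=0$, then $M(s)\le C(r/s)^p$ for $r\le s\le N$.
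\end{theorem}

The proof uses two lemmas, neither of which needs $\phi(\A_N^*)=0$. Note that $\phi(\A)=\E_\A[\phi(\A_\rho);E_\rho]$ for $\rho\ge r$. Define
\[ \tilde M(\rho)=\max\Big\{(r/\rho)^p,\ \max_{r\le\rho'\le\rho}(\rho'/\rho)^pM(\rho')\Big\}. \]

\begin{lemma}\label{locality}
Suppose $A\supset B_\rho$ and $\rho\ge r$.
\begin{enumerate}
\item[(a)] If $K\cap B_\rho=\emptyset$ and $Q=Q_\A(K)\ge1/2$, then
\[ |\phi(\A)-\phi(\A\setminus K)|\le C\tilde M(\rho)(1-Q)^c. \]
\item[(b)] Suppose $\A,\A'$ have the same marked points, which lie on $\p B_\rho$. Suppose also that $A\cap B_s$ and $A'\cap B_s$ have the same component containing $B_\rho$. Then
\[ |\phi(\A)-\phi(\A')|\le C\tilde M(\rho)\,h_A(\rho,s)^{1.8}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Q\,\phi(\A\setminus K)=\E[FY]$, so it suffices to estimate $\E[F(1-Y)]$. On $E_{\rho'}$, let $Y_{\rho'}\ge Y$ be the value of $Y$ for the outer parts at scale $\rho'$. Write
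\[ 1-Y=(1-Y_\rho)+\sum_{r<\rho'\le\rho}(Y_{\rho'}-Y_{\rho'/2})+(Y_r-Y). \]
Multiply by $F$. In each term but the last, condition on the outer parts at the smallest scale that appears in it. This gives
\[ |\E[F(1-Y)]|\le C\tilde M(\rho)\Big[(1-Q)+\sum_{r\le\rho'\le\rho}(\rho/\rho')^p\,\E[Y_{\rho'}-Y;E_{\rho'}]\Big]. \]
Each expectation is at most $1-Q$. Given the outer parts, the mean of $Y_{\rho'}-Y$ is at most the probability that $\hat\gamma$ in $\A_{\rho'}$ meets $K$. By Propositions \ref{hit}(c) and \ref{three}, the expectation is therefore also at most $C(\rho'/\rho)^{2.3}$. Since $2.3>p$, this proves (a).

For (b), compare each domain with the common component. If $h=h_A(\rho,s)$ is not small, the bound $2M(\rho)$ suffices. Otherwise $1-Q\le Ch^{1.8}$. By \eqref{hsub}, each expectation above is now at most $Ch^{1.8}(\rho'/\rho)^{2.3}$.
\end{proof}

\begin{lemma}\label{equi}
Let the model and $F$ depend on $n$. Suppose $\A_n,\A_n'\supset B_{\rho_n}$ with $\rho_n\ge2r_n$, and $\A_n/\rho_n$, $\A_n'/\rho_n$ have the same limit. Then $|\phi(\A_n)-\phi(\A_n')|=o(\tilde M(\rho_n))$.
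\end{lemma}

\begin{proof}
Put the origin at level $0$. We first show that removing an initial segment $\omega$ below level $-4T$ changes $\phi$ by at most $Ce^{-c\sqrt T}\tilde M(\rho)$. Run the walks in $\A$ and $\A\setminus\omega$ until they reach level $-T$. Then $\phi(\A)$ and $\phi(\A\setminus\omega)$ are the expectations of $\phi$ in the resulting slit domains, which contain $B_{\rho/2}$.

By Proposition \ref{mix} and the backtracking estimate, we can couple the stopped walks so that, except with probability $Ce^{-c\sqrt T}$, they have the same tip and agree above level $-2T$. On this event, compare both slit domains with their common part above level $-2T$, using Proposition \ref{hit}(b) and Lemma \ref{locality}(a). On the exceptional event, use $|\phi|\le M(\rho/2)\le C\tilde M(\rho)$.

The same bound holds for final segments. Now remove the segments given by Lemma \ref{core}. Apply Lemma \ref{locality}(a) to pass to the intersection of the two slit domains, and let $T\to\infty$.
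\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Suppose the theorem is false. Then there is a sequence of examples with $\delta\to0$ and $\max_s(s/r)^pM(s)\to\infty$. Let $R$ attain the maximum. Since $M\le1$, we have $R/r\to\infty$. Divide $\phi,M,\tilde M$ by $M(R)$, so that
\begin{equation}\label{norm}
 M(R)=1,\qquad M(s)\le\tilde M(s)\le(R/s)^p\quad\text{for all }s.
\end{equation}
Fix a large $L_1$ and then a much larger $L$, and let $\rho=R/L$. We will find numbers $\alpha$ such that, far enough along the sequence,
\begin{equation}\label{claim}
 |\phi(\A)-\alpha\,\G_\A(0)|\le C(L_1)\,L^{-0.2}\log L
\end{equation}
for all $\A$ with $B_R\subset A$ and $d(0)\le L_1R$.

This gives a contradiction. The supremum $M(R)$ is attained by a domain marked on $\p B_R$, so $|\alpha|\ge c$. Let $R'=\min\{L_1R,N\}$. Then $|\phi(\A_{R'}^*)|\ge c(R/R')^{3/4}$. If $R'=N$, this contradicts the hypothesis. If $R'=L_1R$, it contradicts \eqref{norm} for large $L_1$.

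To prove \eqref{claim}, we first pass to loop-erased walk:
\begin{equation}\label{switch}
 \phi(\A)=\E_\A[\phi(\A_\rho);E_\rho]=\E_\A^0[\phi(\A_\rho);E_\rho]+o(1),
\end{equation}
uniformly in $\A$. The integrand is bounded by $L^p$. If the depth of the origin tends to infinity, both expectations tend to zero. Otherwise, along a subsequence, Proposition \ref{conv} lets us couple the two walks so that they converge to the same $SLE_2$ curve. That curve almost surely enters $B_\rho$ when it first hits the closure, from either end. So the two slit domains have the same limit, and Lemma \ref{equi} gives \eqref{switch}.

Next we express the right side of \eqref{switch} through chords. If a chord $\eta$ of $B_s$ meets $B_\rho$, let $\phi_s(\eta)$ be the value of $\phi$ for $B_s$ slit by the outer parts of $\eta$ at scale $\rho$. Otherwise let $\phi_s(\eta)=0$. Let $s_0$ be a large constant times $\rho$, and let $s_1=\tau_0R$. Define
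\[ f_{s_0}=\phi_{s_0},\qquad f_s(\eta)=\phi_s(\eta)-\phi_{s/2}[\eta],\quad s_0<s\le s_1. \]
These functions are rotation invariant, and $\phi_{s_1}[\gamma]=\sum_sf_s[\gamma]$. We claim that
\begin{equation}\label{fs}
 \|f_s\|\le C\tilde M(\rho)\,(\rho/s)^{2.3}\log(s/\rho).
\end{equation}

Suppose first that the inner segment at scale $\rho$ stays in $B_{s/2}$. Let $s'\le s/2$ be the largest scale whose inner segment stays in $B_{s/2}$. Exactly one chord of $B_s$ and one chord of $B_{s/2}$ meet $B_\rho$, and both contain all of $\gamma\cap B_{s'}$. By Lemma \ref{locality}(b),
\[ \sum_{\eta\subset\gamma}|f_s(\eta)|\le C\tilde M(\rho)\,h(\rho,s')^{1.8}. \]
If $s'<s/2$, the inner segment at scale $2s'$ leaves $B_{s/2}$, and does so within the outer parts at scale $s'$. This event is determined by those outer parts. Its probability is at most $C(s'/s)^{2.3}$, by Propositions \ref{hit}(c) and \ref{three}. Given those outer parts, Proposition \ref{three} bounds the expectation of $h(\rho,s')^{1.8}1_{E_\rho}$ by $C(\rho/s')^{2.3}$. Summing over $s'$ gives the bound in \eqref{fs}.

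If the inner segment at scale $\rho$ leaves $B_{s/2}$, we bound the sum by $2M(\rho)$ times the number of chords of $B_{s/2}$ that meet $B_\rho$. The inner segment is the loop erasure of an excursion in $\A_\rho$. That excursion leaves $B_{s/2}$ with probability at most $Ch(\rho,s/2)^{1.8}$. After each return to $B_\rho$, it leaves again with probability at most $1/2$, by the estimate of Proposition \ref{hit}(b) for random walk with the geodesic drawn from the current point. Proposition \ref{three} completes the proof of \eqref{fs} for $s>s_0$. The same count gives $\|f_{s_0}\|\le CM(\rho)$.

The same argument shows that $\E_\A^0|\phi_{s_1}[\gamma]-\phi(\A_\rho)1_{E_\rho}|$ satisfies the bound \eqref{fs} with $s=s_1$. Now apply Proposition \ref{expand} to each $f_s$. Since $\tilde M(\rho)\le L^p$, the total error is at most
\[ CL^p\log L\,\Big[L^{-2.3}+\sum_s(\rho/s)^{2.3}(s/R)^{5/2}\Big]\le CL^{-0.2}\log L. \]
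This proves \eqref{claim}.
\end{proof}

\section{Choosing $\beta$}\label{flow}

Let $\epsilon=\lambda-1$. We will join a model close to loop-erased walk to the $\lambda$-SAW by a path of good models.

\subsection{Varying the model at one scale}

A \emph{variation at scale $r$} is a derivative $\dot\Lambda$ that is supported on radii in $[r,2r]$ and bounded by $C|\epsilon|$. Divide each loop equally among the dual vertices nearest to its center. Let $F_x(\gamma)$ be the $\dot\Lambda m$-measure of the loops assigned to $x$ that lie in the domain and meet $\gamma$. Then $|F_x|\le C|\epsilon|r^{-2}$, and the derivative of $\log Z_\A$ is $\sum_x\E_\A[F_x]$. We call the variation \emph{balanced} if $\E_{\A_N^*}[F_0]=0$.

At one fixed scale $r_0$, we also allow all radii up to $2r_0$, and a derivative $\dot\beta=O(\epsilon)$. To include $\dot\beta$, treat each vertex as a loop of weight $-\dot\beta$, divided equally among the dual vertices within distance $10r_0$. Constants may depend on $r_0$, which will be absolute.

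Put $k(u)=\min\{u,1/u\}^c$ and $w_\sigma=e^{-c\sqrt{|j_\sigma|}}G_\sigma^{3/2}$.

\begin{lemma}\label{deriv}
Suppose the model is $\delta$-good and the variation is balanced. If $K\subset U(s_*)$ is a hull and $|\vartheta_x|\le1$, then
\begin{equation}\label{dbound}
 \Big|\sum_x\vartheta_x\big(\E_{\A\setminus K}[F_x]-\E_\A[F_x]\big)\Big|\le C|\epsilon|\sum_\sigma w_\sigma\,k(r/d_\sigma).
\end{equation}
The sum is over the cells of both domains. For $\omega,\omega'$ as in (G2), the same bound holds for the logarithmic derivative of the ratio of partition functions in \eqref{X}. In that case the sum is over the cells of all four domains, with levels measured from a fixed crosscut between $\omega$ and $\omega'$.
\end{lemma}

\begin{proof}
Call $x\in D_A$ \emph{interior} if $d(x)/r$ exceeds a large constant. An \emph{item} is either the whole of $F_x$ for an interior $x$, or the term of a single loop assigned to any other $x$. The \emph{span} of an item is the level of $x$ in the first case, and the range of levels of the loop in the second.

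For an interior $x$ next to a cell $\sigma$, Theorem \ref{key}, the Markov property and Proposition \ref{hit}(a) give
\[ |\E[F_x]|\le C|\epsilon|\,d_\sigma^{-2}(r/d_\sigma)^{0.1}G_\sigma^{1.9}. \]
There are $O(d_\sigma^2)$ such $x$. The loops in the other items meet only cells with $d_\sigma\le Cr$. By Lemma \ref{rw2}(c), those that meet both $\sigma$ and slab $j$ have measure at most $Ck(r/d_\sigma)e^{-c|j-j_\sigma|}$. Hence the items whose span meets slab $j$ contribute, in absolute value, at most
\[ S_j=C|\epsilon|\sum_\sigma e^{-c|j-j_\sigma|}\,G_\sigma^{3/2}\,k(r/d_\sigma). \]

Now let $\A'$ be as in Proposition \ref{mix}, and consider the items whose span begins in slab $j\ge C$. They occur in both domains and satisfy the bounds above in both. Proposition \ref{mix} gives a second bound for the difference of their expectations. It is $C|\epsilon|r^{-2}e^{-c\sqrt j}$ for an interior $x$, and $Ce^{-c\sqrt j}$ for the probability of meeting a given loop. Take the geometric mean of the two bounds, with weight $1/100$ on the second. After decreasing $c$, the total difference from these items is at most $e^{-c\sqrt j}S_j$.

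For \eqref{dbound}, use this estimate above level $C$, the symmetric estimate below level $-C$, and the bounds $S_j$ for the remaining items.

For \eqref{X}, split the items of $\A$ into those above level $T_*/2$, those below it, and those whose span contains it. Above, compare $\A$ with $\A\setminus\omega$, and $\A\setminus\omega'$ with $\A\setminus(\omega\cup\omega')$. Below, exchange the roles of $\omega$ and $\omega'$. A point that is interior in $\A$ but not in a slit domain is split there into single loops, which changes spans by a bounded amount. The remaining items meet a bounded range of slabs in each of the four domains.
\end{proof}

\subsection{The path of models}

Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Let $\psi(u)=u\chi'(u)$. For a function $f$ supported in $[1,2]$, let $\langle f\rangle$ denote $\E_{\A_N^*}[F_0]$ when $\dot\Lambda=f(\rad/r)$. Put $\theta=\langle u\psi'\rangle/\langle\psi\rangle$.

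\begin{lemma}\label{theta}
There are $\delta,r_0,L_0$ such that $1\le\theta\le2$ for every model that is $\delta$-good at size $N$ and all $r_0\le r\le N/L_0$.
\end{lemma}

\begin{proof}
We show that $\theta\to5/4$ as $\delta\to0$, $r\to\infty$ and $N/r\to\infty$. Along a subsequence, $(1,\theta)/(1+|\theta|)$ converges to some $(\alpha_1,\alpha_2)$. The function $(u\psi'-\theta\psi)/(1+|\theta|)$ is bounded and its value of $\langle\cdot\rangle$ is zero. Apply Theorem \ref{key} to it in a square of size $Lr$, and pass to the limit using Proposition \ref{conv} and \cite{LTF}. We get, for all large $L$,
\[ \int(\alpha_1u\psi'(u)-\alpha_2\psi(u))\,\pi(u/L)\,u^{-3}\,du=O(L^{-p}). \]
Here $\pi(\varepsilon)$ is the probability that $SLE_2$ in a fixed square meets an independent Brownian loop of radius $\varepsilon$ centered at the center of the square. By \cite{Be}, $\pi(\varepsilon)\asymp\varepsilon^{3/4}$.

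Let $y(L)=\int\psi(u)\pi(u/L)u^{-3}du\asymp L^{-3/4}$. A change of variables turns the last display into $\alpha_1(Ly'+2y)-\alpha_2y=O(L^{-p})$. Hence $\alpha_1\ne0$ and $\alpha_2/\alpha_1=2-3/4$.
\end{proof}

From now on $\delta,r_0,L_0$ are fixed so that all the preceding results hold. Let $t_0=\log r_0$. For a function $a(t)$, let $\mathfrak m_t$ be the model with $\beta=\log4$ and
\[ \Lambda_t=1+\epsilon\chi(u)+a(t)\psi(u),\qquad u=e^{-t}\rad. \]

\begin{proposition}\label{path}
For $|\epsilon|$ small there are a bounded Lipschitz function $a$ on $[t_0,\infty)$, a number $\beta_\lambda=\log4+O(\epsilon)$, and an increasing function $\varepsilon(\cdot)$ with $\varepsilon(0+)=0$, with the following properties.
\begin{enumerate}
\item[(a)] The models $\mathfrak m_t$ and $(\lambda,\beta_\lambda)$ are $C|\epsilon|$-good at every size.
\item[(b)] Let $K\subset U(s_*)$ be a hull and $R=d(g^{-1}(i))$. The values of $\log Q_\A(K)$ for $\mathfrak m_t$ and for $(\lambda,\beta_\lambda)$ differ by at most $\varepsilon(e^t/R)$.
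\item[(c)] For almost every $t$, the left side of \eqref{dbound}, for the model $\mathfrak m_t$ and the variation $\p_t\Lambda_t$, is at most $\varepsilon(e^t/R)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $N$ and let $t_1=\log(N/L_0)$. We have $\p_t\Lambda_t=(\dot a-\epsilon)\psi-a\,u\psi'$. This variation is balanced exactly when
\[ \dot a=\epsilon+\theta a, \]
where $\theta$ is computed in $\mathfrak m_t$ with $r=e^t$. Solve this equation \emph{downward} from $a(t_1)=0$ to $t_0$. As long as the model is $\delta$-good, Lemma \ref{theta} gives $|a|\le|\epsilon|$ and $|\dot a|\le3|\epsilon|$.

From $t_0$, interpolate linearly between $\Lambda_{t_0}$ and the constant $\lambda$, and vary $\beta$ so that the variation is balanced. A walk that meets one of the loops assigned to $0$ at this stage visits a vertex within distance $10r_0$ of $0$. So the required derivative satisfies $|\dot\beta|\le C|\epsilon|$.

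We show that the whole path is $\delta$-good at size $N$. The loops in $B_N$ of radius at least $N/L_0$ have bounded measure, so the initial model is $C|\epsilon|$-good. Suppose the path is $\delta$-good up to some point. We have $\int k(e^t/d)\,dt\le C$ for every $d$, and $\sum_\sigma w_\sigma\le C$ by \eqref{sum}. Integrating Lemma \ref{deriv} shows that $\log Q$ and the logarithm of the ratio in \eqref{X} have changed by at most $C|\epsilon|$. The loop factor in \eqref{X} changes by $O(\epsilon)$, by Lemma \ref{rw2}(b). So the model is in fact $C|\epsilon|$-good at that point. Up to translation, goodness at size $N$ consists of finitely many continuous conditions. If $C|\epsilon|<\delta/2$, the path therefore continues to the end.

Let $N\to\infty$ along a subsequence for which the functions $a$ converge locally uniformly and the final values of $\beta$ converge. This gives (a). The sum $\sum w_\sigma$ over cells at hyperbolic distance more than $T$ from $g^{-1}(i)$ tends to zero as $T\to\infty$, uniformly in the domain. The other cells have $d_\sigma\ge ce^{-2T}R$. So (b) and (c) follow from \eqref{dbound}. In (c) we use that the bound is convex in $\dot a$, and that $\dot a(t)$ lies between the lower and upper limits of the approximating derivatives for almost every $t$.
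\end{proof}

\begin{aside}
The coefficient $a$ is the relevant coupling. Errors in it grow like $e^{5t/4}$ as the scale increases. This is why $\beta$ has to be tuned, and why we solve the equation from large scales to small ones.
\end{aside}

\section{Conformal invariance}\label{conf}

Let $a_*$ be a limit point of $a(t)$ as $t\to\infty$, and put $\mu=\epsilon\chi+a_*\psi$. For $r>0$ and a curve $\gamma$ in a Jordan domain $D$, let
\[ V_D(\gamma)=\int\mu(\rad(\ell)/r)\,1\{\ell\subset D,\ \ell\cap\gamma\ne\emptyset\}\,m(d\ell). \]
For a hull $K\subset U(s_*/2)$ cut off by a smooth crosscut, define
\[ Q^r(D,K)=\Phi_K'(0)\,\frac{\E^{SLE_2}_{D\setminus K}[e^{V_{D\setminus K}}]}{\E_D^{SLE_2}[e^{V_D}]}. \]
Suppose $t_n\to\infty$ and $a(t_n)\to a_*$, and use the mesh $re^{-t_n}$. The density of $\mathfrak m_{t_n}$ with respect to loop-erased walk involves only loops of radius at least $r$, which have bounded measure. By Proposition \ref{conv} for loop-erased walk, and \cite{LTF}, the model converges to $SLE_2$ weighted by $e^{V_D}$. Likewise $Q$ converges to $Q^r(D,K)$.

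\begin{lemma}\label{ward}
If $\varphi$ is univalent in a neighborhood of $\overline\Disk$, then as $r\to0$,
\[ \log Q^r(\varphi(\Disk),\varphi(K))-\log Q^r(\Disk,K)\longrightarrow0, \]
uniformly over the limit points $a_*$.
\end{lemma}

\begin{proof}
There are two sequences $t_n^\pm\to\infty$, satisfying Proposition \ref{path}(c), such that $a(t_n^\pm)\to a_*$ and $\dot a(t_n^\pm)\to v^\pm$ with $v^-\le0\le v^+$. Otherwise $\dot a$ would eventually have one sign, and be bounded away from zero, whenever $a$ is near $a_*$. Then $a$ would leave a neighborhood of $a_*$ and never return.

The variations $\p_t\Lambda_t$ along these sequences tend to $-u\mu'+v^\pm\psi$. Pass to the limit in Proposition \ref{path}(c), and take the convex combination that removes $\psi$. Let $P_D(\ell)$ be the probability that the weighted $SLE_2$ in $D$ meets $\ell$, or zero if $\ell\not\subset D$. Let $x_\ell$ be the center of $\ell$, and $u=\rad(\ell)/r$. For every bounded continuous $\vartheta$ we get
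\begin{equation}\label{trace}
 \Big|\int u\mu'(u)\,\vartheta(x_\ell)\,[P_{D\setminus K}(\ell)-P_D(\ell)]\,m(d\ell)\Big|\le\|\vartheta\|_\infty\,\varepsilon(C_Dr).
\end{equation}

Join the identity to $\varphi$ by a smooth path $\varphi_s$ of maps univalent near $\overline\Disk$. For example, use $(\varphi(s\zeta)-\varphi(0))/s$ together with affine maps. Let $D=\varphi_s(\Disk)$ and $v=(\p_s\varphi_s)\circ\varphi_s^{-1}$. Both $SLE_2$ and the loop measure are conformally invariant. So after pulling back to $\Disk$, the only dependence of $Q^r$ on $s$ is through the radii of the loops. For a loop $\ell\subset D$ with $u\le2$, the radius is Lipschitz in $s$, and at points of differentiability
\[ \p_s\log\rad(\ell)=\Re v'(x_\ell)+O(r^2). \]
To see this, replace $v$ by its quadratic Taylor polynomial at $x_\ell$, with error $O(r^3)$. That polynomial generates M\"obius maps, which change the radius of the enclosing circle at the logarithmic rate $\Re v'(x_\ell)$. This gives an upper bound in both directions of $s$, and hence equality.

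It follows that $\p_s\log Q^r$ is the integral in \eqref{trace} with $\vartheta=\Re v'$, plus an error. The error is $O(r^2)$ times the expected measure of the loops with $1\le u\le2$ that meet the curve in $D$ or in $D\setminus K$. This product is at most a constant times the expected area of the $4r$-neighborhood of the curve. By the first estimate in Proposition \ref{three}, it tends to zero. All bounds are uniform in $s$ and $a_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider the model $(\lambda,\beta_\lambda)$ and any subsequence of the integers $n$. Pass to a further subsequence along which $a(\log n-k)$ converges for each integer $k$. By Lemma \ref{core} and a diagonal argument, we may also assume that
\[ Q_{\A_n}(K_n)\to\Psi(D,K) \]
whenever $K_n\subset U(s_*/2)$ are hulls and $\A_n/n$, $(\A_n\setminus K_n)/n$ converge to $D$, $D\setminus K$. The function $\Psi$ is continuous for this notion of convergence.

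Suppose $D$ has analytic boundary and $K$ is cut off by a smooth crosscut. By Proposition \ref{path}(b), $\log\Psi(D,K)$ is within $\varepsilon(C_De^{-k})$ of $\log Q^r(D,K)$, where $r=e^{-k}$ and $a_*=\lim a(\log n-k)$. Let $k\to\infty$. Lemma \ref{ward} shows that $\Psi$ is conformally invariant on such pairs, and hence on all pairs by continuity. Thus $\Psi$ is a function of the hull in $\Half$. It is invariant under dilations and, by the symmetry of the lattice, under reflection.

The identity $Q_\A(K\cup K')=Q_\A(K)\,Q_{\A\setminus K}(K')$ shows that $\Psi$ is multiplicative under composition of the maps $\Phi_K$. We now argue as in \cite[Proposition 3.3]{LSW03}. Let $K_t$ be the hulls for which $\Phi_{K_t}$ is the flow of the vector field $2\zeta/(\zeta-1)$. Multiplicativity gives $\Psi(K_t)=\Phi_{K_t}'(0)^b$ for some $b$ and all small $t$. By the Loewner equation, every hull in $U(s_*/4)$ is a limit of compositions of dilates of these hulls. So $\Psi(K)=\Phi_K'(0)^b$ for all such $K$. By (G1), $b=1+O(\epsilon)$.

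Proposition \ref{conv} now shows that the walk converges to $SLE_\kappa$, with $\cent=-2\lambda$ and $\kappa$ near $2$. This determines $\kappa$, so the limit does not depend on the subsequence. When the boundary arcs converge uniformly, so do the uniformizing maps. This proves the first assertion.

For the second, the measure $W_{A_n\setminus nK}/Z_{\A_n}$ has density $Y\in[0,1]$ with respect to $\Prob_{\A_n}$. Almost surely, $SLE_\kappa$ either avoids $K$ or enters its interior. By \cite{LTF}, $Y$ converges jointly with the curve to
\[ 1\{\gamma\cap K=\emptyset\}\exp\Big\{\frac\cent2\,m_D(\gamma,K)\Big\}. \]
This is the density that defines $\mu_{D\setminus K}(z,w)$ in \cite{L11}, and its expectation is positive. Bounded convergence completes the proof.
\end{proof}

\end{document}
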